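\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sph}{\mathbb S^2}
\newcommand{\CC}{\mathcal C}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\dlog}{dlog}

\begin{document}

\title[The BNSR invariants of the pure braid groups]{The BNSR invariants of the pure braid groups of the disc and the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the Bieri--Neumann--Strebel--Renz invariants $\Sigma^m$ of the pure braid groups $P_n$ and $P_n(\Sph)$ for all $m$ and $n$. A character that vanishes on the centre lies in $\Sigma^m$ if and only if the curves on whose Dehn twists it is positive span an $(m-1)$-acyclic subcomplex of the curve complex. The homotopical and homological invariants coincide. We also show that a character outside $\Sigma^m(P_n)$ involves at most $4m$ strands, which is sharp, and we list explicitly the subspheres that form the complement of $\Sigma^2$. As a consequence, a subgroup of $P_n$ containing the commutator subgroup is of type $F_m$ if and only if all its projections to $4m$ strands are.
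\end{abstract}

\maketitle

\section{Introduction}

The Bieri--Neumann--Strebel--Renz invariants $\Sigma^1(G)\supset\Sigma^2(G)\supset\cdots$ of a group $G$ of type $F_\infty$ are open subsets of its character sphere $S(G)$, introduced in \cite{BNS,BR,Renz}. Among the subgroups that contain the commutator subgroup $G'$, the invariant $\Sigma^1$ detects the finitely generated ones, $\Sigma^2$ the finitely presented ones and $\Sigma^m$ those of type $F_m$. The homological invariants $\Sigma^m(G;\Z)$ do the same for type $FP_m$. The whole sequence is understood for few groups. The model result concerns right-angled Artin groups, where the answer is given by connectivity properties of a simplicial complex attached to the character \cite{BB,MMV}.

For a surface $M$, the pure braid group $P_n(M)$ is the fundamental group of the space of ordered $n$-tuples of distinct points of $M$. The disc gives the Artin pure braid group $P_n$. Its standard generators $A_{i,j}$, $1\le i<j\le n$, form a basis of its abelianization, and its centre is generated by the full twist $\Delta$.

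Koban, McCammond and Meier \cite{KMM} proved that the complement of $\Sigma^1(P_n)$ consists of $\binom n3+\binom n4$ circles. Pereiro and Sgobbi \cite{PS} transferred this result to the sphere and found $\Sigma^1$ for the torus and the Klein bottle. The first invariant of every quasi-projective group has since been described in terms of pencils \cite{Liu} (see also \cite{Rogov}), extending Delzant's theorem \cite{Del}. Much less is known about $P_n$ in higher degrees. Zaremsky \cite{Z} showed that the sequence $\Sigma^m(P_n)$ decreases strictly until $m=n-2$ and is constant afterwards, and upper bounds come from cohomology jump loci \cite{PaSu,Suciu}. To our knowledge, even $\Sigma^2(P_n)$ has not been determined for general $n$.

We treat the disc and the sphere together. Let $\Omega$ be a set of $N\ge4$ points of $\Sph$ and let $G_\Omega$, or $G_N$, be the pure mapping class group of $(\Sph,\Omega)$. Then
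\[
P_n\cong G_{n+1}\times\langle\Delta\rangle\qquad\text{and}\qquad P_N(\Sph)\cong G_N\times\Z_2
\]
(see \cite[Theorem 4]{GG}). A character of $P_n$ with $\chi(\Delta)\neq0$ lies in every $\Sigma^m$. All other characters of these braid groups come from $G_\Omega$, and their membership in $\Sigma^m$ can be decided in $G_\Omega$ (Proposition \ref{prop:ext}).

A character $\chi$ of $G_\Omega$ is the same thing as a real symmetric matrix $(\chi_{ij})_{i,j\in\Omega}$ with zero diagonal and zero row sums. Here $\chi_{ij}$ is the value of $\chi$ on the Dehn twist about a curve enclosing just $i$ and $j$. For $P_n$ this means that $\chi_{ij}=\chi(A_{i,j})$ for $i<j\le n$, the last row and column being determined by the row sums. The \emph{support} $\supp\chi$ is the set of points with a non-zero row. It has at least four elements if $\chi\neq0$, and we call $\chi$ \emph{elementary} if it has exactly four. The theorem of \cite{KMM} says that the complement of $\Sigma^1$ consists of the elementary characters. Our first result extends the bound on the support to all degrees.

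\begin{theorem}\label{th:local}
If $|\supp\chi|>4m$, then $[\chi]\in\Sigma^m(G_\Omega)$. The bound is sharp: a sum of $m$ elementary characters with disjoint supports does not lie in $\Sigma^m(G_\Omega;\Z)$.
\end{theorem}

Thus $\Sigma^m(P_{4m})$ determines $\Sigma^m(P_n)$ for every $n$. In degree two we obtain the complete list.

\begin{theorem}\label{th:two}
We have $\Sigma^2(G_\Omega)=\Sigma^2(G_\Omega;\Z)$. A non-zero character $\chi$ lies outside this set if and only if one of the following holds.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The support of $\chi$ has at most five points.
\item $\chi$ is a sum of two elementary characters.
\item The support lies in a set of six points, which can be labelled $1,2,3,4,x,y$ so that, for some real numbers with $r_1+r_2+r_3+r_4=0$,
\[
\chi_{ij}=r_i+r_j\quad(i\ne j),\qquad \chi_{ix}=\chi_{iy}=-r_i,\qquad \chi_{xy}=0 .
\]
\item The support lies in a set of six points having a fixed-point-free involution $i\mapsto i'$ such that $\chi_{i'j'}=-\chi_{ij}$ for all $i,j$.
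\end{enumerate}
\end{theorem}

For $N\ge5$, the complement of $\Sigma^2$ is therefore a union of $\binom N5$ spheres of dimension four, $45\binom N6+70\binom N7+35\binom N8$ spheres of dimension three and $30\binom N6$ spheres of dimension two. Families (a) and (b) come from forgetting points. The other two are less expected. Family (c) comes from the change of variables in Anderson's proof of the Selberg integral \cite{An}, and family (d) from the Keel--Vermeire divisors of $\overline{\mathcal M}_{0,6}$ \cite{Ver}.

Let $\CC^+_\chi$ be the full subcomplex of the curve complex of $(\Sph,\Omega)$ spanned by the curves $\gamma$ whose Dehn twist satisfies $\chi(T_\gamma)>0$. Our main theorem holds in every degree.

\begin{theorem}\label{th:main}
For every $m\ge1$ and every non-zero character $\chi$ of $G_\Omega$, the following are equivalent:
\begin{enumerate}[label=\textup{(\arabic*)}]
\item $[\chi]\in\Sigma^m(G_\Omega)$;
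\item $[\chi]\in\Sigma^m(G_\Omega;\Z)$;
\item $\widetilde H_i(\CC^+_\chi;\Z)=0$ for all $i<m$.
\end{enumerate}
\end{theorem}

In particular, the answer depends only on which of the sums $\sum_{\{i,j\}\subset I}\chi_{ij}$, $I\subset\Omega$, are positive. The complex $\CC^+_\chi$ is infinite, and for $m\ge3$ we do not give a list like that of Theorem \ref{th:two}. Criteria of a similar shape, for generic characters of groups acting with a strong fundamental domain, appear in \cite{AEM}.

\begin{cor}\label{cor:sub}
Let $n\geq3$ and $P_n'\le H\le P_n$. Then $H$ is of type $F_m$ if and only if it is of type $FP_m$. If $n\ge4m$, this happens if and only if each image of $H$ in $P_{4m}$, obtained by forgetting $n-4m$ strands, is of type $F_m$. The number $4m$ cannot be lowered.
\end{cor}

Sections \ref{sec:sigma} and \ref{sec:braid} collect what we need about $\Sigma^m$ and about $G_\Omega$. In Section \ref{sec:local} we deduce Theorem \ref{th:local} from the connectivity of a complex of arcs. Section \ref{sec:comp} contains the proofs of Theorems \ref{th:two} and \ref{th:main}. Section \ref{sec:appl} gives applications to subgroups and to resonance varieties.

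\section{Preliminaries on $\Sigma^m$}\label{sec:sigma}

Let $G$ be of type $F_\infty$. The sphere $S(G)$ consists of the non-zero homomorphisms $\chi:G\to\R$ up to positive scaling. Let $X$ be the $m$-skeleton of the universal cover of a $K(G,1)$ with finite skeleta, and let $h:X\to\R$ be continuous with $h(gx)=\chi(g)+h(x)$. Then $[\chi]\in\Sigma^m(G)$ if for every $t$ there is $s\le t$ such that the inclusion $\{h\ge t\}\subset\{h\ge s\}$ is trivial on $\pi_i$ for $i<m$. Reduced homology in place of $\pi_i$ gives $\Sigma^m(G;\Z)$. We put $\Sigma^0(G)=S(G)$.

Both sets are open and invariant under automorphisms, and
\begin{equation}\label{eq:hur}
\Sigma^1(G)=\Sigma^1(G;\Z),\qquad \Sigma^m(G)=\Sigma^2(G)\cap\Sigma^m(G;\Z)\quad(m\ge2).
\end{equation}
These facts and the next theorem are in \cite{BR,Renz}.

\begin{theorem}\label{th:BR}
A subgroup $H\ge G'$ is of type $F_m$ (resp.\ $FP_m$) if and only if every $[\chi]$ with $\chi(H)=0$ lies in $\Sigma^m(G)$ (resp.\ $\Sigma^m(G;\Z)$).
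\end{theorem}

In the rest of this section all groups, including stabilizers, are of type $F_\infty$.

\begin{prop}[\cite{MMV2}, Lemma 2.1]\label{prop:centre}
If $\chi$ is non-zero on the centre of $G$, then $[\chi]\in\Sigma^m(G)$ for all $m$.
\end{prop}

\begin{theorem}[Meinert, Schmitt; see \cite{MMV}, Section 3]\label{th:action}
Let $G$ act cocompactly on an $(m-1)$-connected CW-complex. Suppose that, for every cell $\sigma$ of dimension $p\le m$, the restriction of $\chi$ to the stabilizer $G_\sigma$ is non-zero and lies in $\Sigma^{m-p}(G_\sigma)$. Then $[\chi]\in\Sigma^m(G)$. If the complex is only $(m-1)$-acyclic, then $[\chi]\in\Sigma^m(G;\Z)$.
\end{theorem}

For example, if $F$ is normal in $G$ and $[\chi|_F]\in\Sigma^1(F)$, then the action on a Cayley graph of $G/F$ shows that $[\chi]\in\Sigma^1(G)$.

\begin{prop}[Meinert's inequality; see \cite{Ge}, Lemma 9.1]\label{prop:prod}
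If a character $\chi$ of $G_1\times G_2$ is non-zero on both factors, then $[\chi]\in\Sigma^1(G_1\times G_2)$. If moreover $[\chi|_{G_1}]\in\Sigma^1(G_1)$, then $[\chi]\in\Sigma^2(G_1\times G_2)$.
\end{prop}

\begin{prop}[\cite{KMM}, Section 1]\label{prop:comm}
Let $\mathcal J\subset G$ be a set of elements with non-zero $\chi$-value whose commutation graph is connected. If $G$ is generated by elements each of which commutes with some member of $\mathcal J$, then $[\chi]\in\Sigma^1(G)$.
\end{prop}

The last fact is also standard.

\begin{prop}\label{prop:ext}
Let $\pi:G\to\bar G$ be onto, with kernel of type $F_\infty$. Then $[\chi]\in\Sigma^m(\bar G)$ if and only if $[\chi\circ\pi]\in\Sigma^m(G)$, and likewise for the homological invariants.
\end{prop}

\begin{proof}
There is a $K(G,1)$ with finite skeleta that is a stack over a $K(\bar G,1)$ with finite skeleta, with fibre a $K(\ker\pi,1)$ \cite[Theorem 7.1.10]{Geo}. The map of universal covers is a stack with contractible fibres, hence a homotopy equivalence over every subcomplex. Now pull back the function $h$.
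\end{proof}

\section{Preliminaries on the pure braid groups}\label{sec:braid}

We refer to \cite{FM} for the basic facts on mapping class groups. A \emph{curve} is an isotopy class of simple closed curves in $\Sph\setminus\Omega$ that divides $\Omega$ into two sets, its \emph{sides}, each with at least two points. The simplices of the curve complex are the sets of pairwise disjoint curves, also when $N=4$. For $I\subset\Omega$ put
\[
\chi(I)=\sum_{\{i,j\}\subset I}\chi_{ij}.
\]
Then $\chi(I)=\chi(\Omega\setminus I)$, and this number is $\chi(T_\gamma)$ for every curve $\gamma$ with side $I$. An orientation-reversing homeomorphism fixing $\Omega$ pointwise takes $\chi$ to $-\chi$, so all the invariants of $G_\Omega$ are symmetric.

As in \cite{KMM}, we call $\{i,j\}$ an \emph{edge} of \emph{weight} $\chi_{ij}$, and call $i,j$ \emph{neighbours}, if $\chi_{ij}\neq0$. Every point of the support has at least two neighbours. A symmetric $4\times4$ matrix with zero diagonal has zero row sums exactly when complementary pairs have equal entries and the three resulting values add up to zero. This describes the elementary characters.

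For $A\subset\Omega$ with $|\Omega\setminus A|\ge3$, let $F_A$ be the kernel of the forgetful epimorphism $G_\Omega\to G_{\Omega\setminus A}$. It is an iterated extension of finitely generated free groups. A character factors through $G_{\Omega\setminus A}$ exactly when its support misses $A$. By Proposition \ref{prop:ext}, we may therefore replace $\Omega$ by any subset containing $\supp\chi$ when deciding whether $[\chi]\in\Sigma^m$.

The stabilizer of a simplex $\sigma$ of the curve complex is a central extension
\begin{equation}\label{eq:stab}
1\longrightarrow\langle T_\gamma:\gamma\in\sigma\rangle\longrightarrow(G_\Omega)_\sigma\longrightarrow\prod_S G_S\longrightarrow1 ,
\end{equation}
where $S$ runs over the pieces obtained by cutting along $\sigma$ and collapsing each boundary circle to a marked point. If $\chi(I)=0$, we write $\chi^I$ for the character of $G_{I\cup\{*\}}$ with entries $\chi_{ij}$ for $i,j\in I$. When $\chi$ kills the twists in \eqref{eq:stab}, it induces $\chi^I$ on a piece that comes from a disc with marked points $I$.

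To show that a character lies outside $\Sigma^m$ we use the resonance varieties
\[
\mathcal R^m(G)=\{\chi\in H^1(G;\R): H^m\bigl(H^*(G;\R),\,\chi\cup\cdot\,\bigr)\neq0\},
\]
which are Zariski closed. If the complement of a complex hyperplane arrangement is a $K(G,1)$, then by \cite[Section 16]{PaSu}
\begin{equation}\label{eq:res}
0\neq\chi\in\mathcal R^m(G)\quad\Longrightarrow\quad[\chi]\notin\Sigma^m(G;\Z).
\end{equation}
This applies to $G_\Omega$ and to the Artin pure braid group $P_\Omega$ with strands indexed by $\Omega$. The epimorphism $P_\Omega\to G_\Omega$ has kernel of type $F_\infty$, so it suffices to test $\chi$ in $P_\Omega$. The ring $H^*(P_\Omega;\R)$ is generated by the classes $e_{ij}$ of the forms $\frac1{2\pi\sqrt{-1}}\dlog(z_i-z_j)$, and $\chi=\sum_{i<j}\chi_{ij}e_{ij}$. We omit the constant factor from now on.

Disjoint triples $I_1,\dots,I_m\subset\Omega$, placed in disjoint discs, give a subgroup $P_{I_1}\times\dots\times P_{I_m}$. For $\lambda_k\in H_1(P_{I_k};\R)$, evaluation on $\pm\lambda_1\times\dots\times\lambda_m$ is a linear form $\ell$ on $H^m(P_\Omega;\R)$ with $\ell(\eta_1\cdots\eta_m)=\det(\eta_j(\lambda_k))$. If all $\chi(\lambda_k)$ vanish, then $\ell$ kills $\chi\cup H^{m-1}$. Hence, for $\beta\in H^m(P_\Omega;\R)$,
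\begin{equation}\label{eq:test}
\chi(\lambda_k)=0\ \text{for all }k,\quad\chi\beta=0,\quad\ell(\beta)\neq0\quad\Longrightarrow\quad\chi\in\mathcal R^m(P_\Omega).
\end{equation}

\begin{lemma}\label{lem:sum}
Let $\psi_1,\dots,\psi_m$ be elementary characters with supports $Q_1,\dots,Q_m$. Suppose that there are disjoint triples $I_k\subset Q_k$ with $|I_k\cap Q_j|\le1$ for $j\ne k$. Then $\chi=\sum\psi_k$ lies in $\mathcal R^m(P_\Omega)$, and $[\chi]\notin\Sigma^m(G_\Omega;\Z)$.
\end{lemma}

\begin{proof}
Choose $\eta_k$ supported on $Q_k$ and independent of $\psi_k$. Since $G_{Q_k}$ is free, $\psi_k\eta_k=0$. So $\beta=\eta_1\cdots\eta_m$ satisfies $\chi\beta=0$. Restriction to $P_{I_k}$ is injective on characters supported on $Q_k$, and kills those supported on $Q_j$ for $j\neq k$. Choose $\lambda_k$ with $\psi_k(\lambda_k)=0$ and $\eta_k(\lambda_k)=1$. Then $\ell(\beta)=1$, and \eqref{eq:test} and \eqref{eq:res} apply.
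\end{proof}

\section{Characters with more than $4m$ points in their support lie in $\Sigma^m$}\label{sec:local}

A \emph{star forest} consists of a set $W\subset\Omega$ of \emph{leaves} and a map $h:W\to\Omega\setminus W$ assigning to each leaf its \emph{hub}. Let $\mathcal A$ be the following complex. A vertex is an isotopy class of arcs from a leaf $x$ to $h(x)$ with interior in $\Sph\setminus\Omega$. Vertices span a simplex if their leaves are distinct and their interiors can be made disjoint. In the next lemma we allow $N=3$. Its proof uses Hatcher's surgery argument \cite{Ha}, together with the common link of an arc and its modification, as in \cite{BFMWZ}.

\begin{lemma}\label{lem:arc}
Let $\sigma$ be a possibly empty simplex of $\mathcal A$, and let $k$ be the number of leaves not used by $\sigma$. Then $L=\lk(\sigma)$ is $(\lceil k/2\rceil-2)$-connected.
\end{lemma}

\begin{proof}
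We use induction on $k$, for all $\Omega$ and all star forests at once. Since $\sigma$ does not separate the sphere, $L\neq\emptyset$ when $k\ge1$. This settles $k\le2$. Let $k\ge3$ and $q=\lceil k/2\rceil-2$. Fix an unused leaf $x$ and a vertex $\alpha\in L$ with leaf $x$. Let $L_0\subset L$ be spanned by the arcs with leaf different from $x$. Then $L$ is obtained from $L_0$ by coning off the links of the arcs with leaf $x$, which are $(q-1)$-connected by induction. So every map $S^p\to L$ with $p\le q$ is homotopic to a simplicial map $f$ into $L_0$.

Call $\beta,\beta'\in L_0$ \emph{twins} if they have the same leaf and bound a disc whose interior contains $x$ and no other point of $\Omega$. Let $L(\beta,\beta')$ be the intersection of their links in $L_0$. The arcs of $\sigma$ and of $L(\beta,\beta')$ lie outside the disc, because their leaves do. Collapsing the disc onto $\beta$ identifies $L(\beta,\beta')$ with the link of $\sigma\cup\{\beta\}$ in the complex obtained by forgetting $x$. That simplex has $k-2$ unused leaves, so $L(\beta,\beta')$ is $(q-1)$-connected.

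For each pair of twins, attach to $L$ the contractible join $[\beta,\beta']*L(\beta,\beta')$ along the $q$-connected suspension $\{\beta,\beta'\}*L(\beta,\beta')$. The resulting complex $L^+$ has the same homotopy groups as $L$ in degrees at most $q$. It therefore suffices to contract $f$ in $L^+$.

Put $\alpha$, the arcs of $\sigma$ and the arcs in the image of $f$ in minimal position, without triple crossings. If some arc in the image crosses $\alpha$, let $\beta$ be the one with the crossing nearest to $x$. Push a parallel copy of $\beta$ along $\alpha$ and over $x$. This gives a twin $\beta'$ with fewer crossings with $\alpha$. It is disjoint from $\sigma$ and from every arc in the image that is adjacent to $\beta$. Replacing $\beta$ by $\beta'$ gives a simplicial map into $L_0$ that is contiguous to $f$ in $L^+$. After finitely many steps the image lies in the link of $\alpha$, so $f$ is null-homotopic.
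\end{proof}

Given $\chi$ and a star forest, call a subset $U\subset W$ \emph{dead} if
\[
\chi\bigl(\{v\}\cup(U\cap h^{-1}(v))\bigr)=0\quad\text{for every hub }v.
\]
The empty set is dead.

\begin{lemma}\label{lem:forest}
For $\chi\neq0$ there is a star forest with at least $|\supp\chi|/2$ leaves such that no two dead sets differ by a single leaf.
\end{lemma}

\begin{proof}
A minimal set of edges covering $\supp\chi$ is a disjoint union of stars. Among all covers by disjoint stars, each with at least one edge, choose one with the most stars. At least half of the points are leaves. In a star with three or more leaves no two leaves are neighbours, since otherwise they could be split off as a new star.

Let $x\in W\setminus U$, $v=h(x)$ and $I=\{v\}\cup(U\cap h^{-1}(v))$. If no two leaves of $v$ are neighbours, then $\chi(I\cup\{x\})-\chi(I)=\chi_{xv}\neq0$. Otherwise $v$ has two leaves, and one of $I$, $I\cup\{x\}$ is an edge. In both cases $U$ and $U\cup\{x\}$ are not both dead.
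\end{proof}

\begin{proof}[Proof of Theorem \ref{th:local}]
The second assertion follows from Lemma \ref{lem:sum}. For the first, take the forest of Lemma \ref{lem:forest}. It has $k>2m$ leaves, so $\mathcal A$ is $(m-1)$-connected. Call a simplex dead if its set of leaves is dead. Let $\mathcal P$ be the full subcomplex of the barycentric subdivision of $\mathcal A$ spanned by the simplices that are not dead.

We recover $\mathcal A$ from $\mathcal P$ by adding the barycentres of the dead simplices in order of decreasing dimension. Let $\sigma$ be dead, with leaf set $U$ of size $u\ge2$. Its barycentre is attached along $\Lambda*\lk(\sigma)$, where $\Lambda$ is the order complex of the subsets of $U$ that are not dead.

The complex $\Lambda$ is a deformation retract of the complement, in the sphere $\partial\sigma=S^{u-2}$, of the order complex of the dead non-empty proper subsets of $U$. In a chain of dead sets from $\emptyset$ to $U$, each step adds at least two leaves. So the removed complex has dimension at most $\lfloor u/2\rfloor-2$, that is, codimension at least $\lceil u/2\rceil$. By general position $\Lambda$ is $(\lceil u/2\rceil-2)$-connected. By Lemma \ref{lem:arc}, $\Lambda*\lk(\sigma)$ is then $(\lceil u/2\rceil+\lceil(k-u)/2\rceil-2)$-connected, hence $(m-1)$-connected. It follows that $\mathcal P$ is $(m-1)$-connected.

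The group $G_\Omega$ acts cocompactly on $\mathcal P$. Each cell stabilizer is the stabilizer of a simplex $\sigma$ of $\mathcal A$ that is not dead. The twists about the boundaries of regular neighbourhoods of the stars of $\sigma$ are central in it, and the quotient by them is the pure mapping class group of the sphere with these stars collapsed. So the stabilizer is of type $F_\infty$, and $\chi$ is non-zero on its centre. Proposition \ref{prop:centre} and Theorem \ref{th:action} give $[\chi]\in\Sigma^m(G_\Omega)$.
\end{proof}

\section{Computation of the BNSR invariants of $P_n$ and $P_n(\Sph)$}\label{sec:comp}

We begin with degree two, because \eqref{eq:hur} will then reduce Theorem \ref{th:main} to a homological statement.

\subsection{Computation of $\Sigma^2$}

\begin{prop}\label{prop:out}
The non-zero characters of types \textup{(a)--(d)} lie outside $\Sigma^2(G_\Omega;\Z)$.
\end{prop}

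\begin{proof}
In each case we show that $\chi$ is resonant in degree two and apply \eqref{eq:res}. As $\mathcal R^2$ is closed, it suffices to treat a generic member of each family.

(a) The Betti numbers of $G_5$ are $1,5,6$. So multiplication by $\chi$ from $H^1$ to $H^2$ is never onto, and $H^3=0$.

(b) If the two supports share three or more points, we are in case (a). Otherwise Lemma \ref{lem:sum} applies. When there are two common points, we put one in each triple.

(c) Write $\eta_r$ for the character given by $r=(r_1,\dots,r_4)$. It is represented by $-\sum r_i\dlog\rho_i$, where
\[
\rho_i=\frac{(z_i-z_x)(z_i-z_y)}{\prod_{j\le4,\,j\ne i}(z_i-z_j)}.
\]
The residue theorem gives $\sum\rho_i=0$. Hence these holomorphic forms are pulled back from a plane in $\mathbb P^3$, and any product of three of them vanishes. So $\chi=\eta_r$ annihilates $\beta=\eta_{(1,-1,0,0)}\,\eta_{(0,0,1,-1)}$. For $I_1=\{1,2,x\}$ and $I_2=\{3,4,y\}$, take $\lambda_1=r_1A_{2,x}-r_2A_{1,x}$ and $\lambda_2=r_3A_{4,y}-r_4A_{3,y}$. Then $\chi(\lambda_k)=0$ and $\ell(\beta)=(r_1+r_2)(r_3+r_4)$, which is generically non-zero. Now use \eqref{eq:test}.

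(d) Name the points $1,2,3,1',2',3'$, and put
\[
p_0=(z_1-z_{2'})(z_2-z_{3'})(z_3-z_{1'}),\qquad q_0=(z_{1'}-z_2)(z_{2'}-z_3)(z_{3'}-z_1).
\]
Expanding, we find that
\[
f=p_0+q_0=\sum_{\text{cyclic}}z_1z_{1'}(z_3+z_{3'}-z_2-z_{2'})
\]
is invariant under each transposition $(k\ k')$. For $k=1,2,3$ let $p_k,q_k$ be the images of $p_0,q_0$ under $(k\ k')$. Then $p_k+q_k=f$ for $0\le k\le3$, so
\begin{equation}\label{eq:KV}
\dlog p_k\wedge\dlog q_k=\dlog(p_k/q_k)\wedge\dlog f .
\end{equation}
Let $a_k,b_k$ be the classes of $\dlog p_k,\dlog q_k$. Each $a_k-b_k$ is of type (d). Put
\[
\chi=\sum_{k=0}^3c_k(a_k-b_k),\qquad\beta=\sum_{k=0}^3c_k\,a_kb_k .
\]
If $\omega$ is the logarithmic form representing $\chi$, then \eqref{eq:KV} shows that $\omega\wedge\dlog f$ represents $\beta$. Hence $\chi\beta=0$.

Take $I_1=\{1,2,3\}$ and $I_2=\{1',2',3'\}$. On $P_{I_1}\times P_{I_2}$ the classes $a_0,b_0$ vanish. Now read indices cyclically in $\{1,2,3\}$, and write $\varepsilon_k=e_{k,k+1}$ and $\varepsilon'_k=e_{k',(k+1)'}$. Then $a_k$ restricts to $\varepsilon_{k-1}+\varepsilon'_k$ and $b_k$ to $\varepsilon_k+\varepsilon'_{k-1}$. So $\chi$ restricts to $\sum w_k(\varepsilon_k-\varepsilon'_k)$, where $w_k=c_{k+1}-c_k$. Since $a_0\neq b_0$, the characters $\chi$ fill a space of dimension at least three. This is all of family (d) for the given involution, whose members are determined by $\chi_{12'},\chi_{23'},\chi_{31'}$.

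Finally, choose $\varepsilon_k(\lambda_1)=\varepsilon'_k(\lambda_2)=l_k$ with $(l_1,l_2,l_3)=(w_2,-w_1,0)$. Then $\chi(\lambda_1)=\chi(\lambda_2)=0$ and
\[
\ell(\beta)=\sum_{k=1}^3 c_k(l_{k-1}^2-l_k^2)=\sum_{k=1}^3 w_kl_k^2=-w_1w_2w_3,
\]
which is generically non-zero.
\end{proof}

For the converse we assume, up to and including Lemma \ref{lem:six}, that $\supp\chi=\Omega$ and $N\ge6$. We first study $\Sigma^1$ of the groups $F_A$.

\begin{lemma}\label{lem:pair}
Let $F=F_{\{x,y\}}$. If $[\chi|_F]\notin\Sigma^1(F)$, then some elementary character has the same rows $x$ and $y$ as $\chi$.
\end{lemma}

\begin{proof}
Place $x$ and $y$ at the poles and $B=\Omega\setminus\{x,y\}$ on the equator. For $p\in B$, let $X_p$, $Y_p$ and $Z_p$ be the twists about the boundaries of neighbourhoods of the meridian arc $xp$, the meridian arc $yp$, and their union. The $X_p$ generate the point-pushing group $F_{\{x\}}$, the $Y_p$ generate $F_{\{y\}}$, and these two groups generate $F$. The twist $X_p$ commutes with $Y_q$ for $p\neq q$, and $Z_p$ commutes with $X_p$ and $Y_p$. Also $Y_p\in Z_pF_{\{x\}}$ and $\chi(Z_p)=\chi_{xy}+\chi_{xp}+\chi_{yp}$.

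Let $B_x,B_y\neq\emptyset$ be the sets of neighbours of $x,y$ in $B$, with $|B_x|\le|B_y|$. We apply Proposition \ref{prop:comm} to $\mathcal J=\{X_p:p\in B_x\}\cup\{Y_q:q\in B_y\}$, possibly enlarged by one element.

Suppose that $|B_x|\ge2$. Every $X_p$ and every $Y_p$ commutes with a member of $\mathcal J$. The commutation graph of $\mathcal J$ is connected unless $B_x=B_y=\{i,j\}$, and in that case adding $Z_i$ connects it. So we must have $B_x=B_y=\{i,j\}$ and $\chi(Z_i)=0$. The row sums give $\chi_{yi}=\chi_{xj}$ and $\chi_{xi}=\chi_{yj}$, as required.

Suppose that $B_x=\{i\}$, so that $\chi_{xy}=-\chi_{xi}$ and $\chi(Z_i)=\chi_{yi}$. If $B_y=\{j\}$ with $j\neq i$, then $\chi_{yj}=\chi_{xi}$ and we are done. Otherwise $i\in B_y$ or $|B_y|\ge2$. Add $Z_i$ to $\mathcal J$ if $i\in B_y$. The graph is then connected, and every $X_p$ commutes with a member of $\mathcal J$. The elements $Z_i$ and $Y_q$, $q\neq i$, commute with $X_i$, and together with the $X_p$ they generate $F$. This contradicts the hypothesis.
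\end{proof}

\begin{lemma}\label{lem:fibre}
Let $|\Omega\setminus A|=4$. If $[\chi|_{F_A}]\notin\Sigma^1(F_A)$, then $\chi$ is of type \textup{(b)}.
\end{lemma}

\begin{proof}
For distinct $x,y\in A$, the group $F_{\{x,y\}}$ is normal in $F_A$. By the remark after Theorem \ref{th:action} and Lemma \ref{lem:pair}, some elementary character $\psi^{xy}$ has the same rows $x,y$ as $\chi$. Fix $x$. It suffices to show that $\psi^{xy}$ does not depend on $y$, for then $\chi-\psi^{xy}$ is supported on $\Omega\setminus A$.

An elementary character is determined by its support and one non-zero row. So we are done if $x$ has three neighbours. Otherwise $x$ has two neighbours $i,j$, and the edges of $\psi^{xy}$ form a cycle $x,i,k(y),j$ with alternating weights. Then every point of $A$ has exactly two neighbours. Consequently every $\psi^{yz}$ is such a cycle, and two points of $A$ that are not neighbours have opposite rows.

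Suppose that $k(y)\neq k(z)$. If $y=k(y)$ and $z=k(z)$, then rows $y$ and $z$ are both opposite to row $x$. So $y,z$ are not neighbours and have equal rows, which is impossible. We may thus assume that $y=i$, with neighbours $x$ and $k(y)$. Then $z\neq k(z)$, since otherwise $z$ would be a third neighbour of $i$. Hence $z=j$, with neighbours $x$ and $k(z)$. Again $y,z$ are not neighbours and their rows are not opposite, a contradiction.
\end{proof}

The next proposition turns the problem into a finite one.

\begin{prop}\label{prop:sep}
Suppose that $[\chi]\notin\Sigma^2(G_\Omega)$ and that $\chi$ is not of type \textup{(b)}. Then $\chi$ has the following property.
\begin{enumerate}[label=\textup{(S)}]
\item For any two disjoint edges $e,e'$ there is a partition $\Omega=I\sqcup R\sqcup J$ with $e\subset I$, $e'\subset J$, $|I|=|J|=3$ and $\chi(I)=\chi(J)=0$, such that $\chi^{I\cup R}$ and $\chi^{J\cup R}$ are elementary.
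\end{enumerate}
\end{prop}

\begin{proof}
Let $Q=e\cup e'$ and $A=\Omega\setminus Q$. Let $\gamma$ be a curve of $(\Sph,Q)$ with sides $e$ and $e'$. Its stabilizer in the free group $G_Q$ is the free factor $\langle T_\gamma\rangle$. Let $K\le G_\Omega$ be the preimage of this factor. Then $G_\Omega$ acts cocompactly on a tree with vertex stabilizers conjugate to $K$ and edge stabilizers $F_A$. By Lemma \ref{lem:fibre} and Theorem \ref{th:action}, $[\chi|_K]\notin\Sigma^2(K)$.

Let $Y$ be the full subcomplex of the curve complex on the curves that become $\gamma$ when $A$ is forgotten. An element of $G_\Omega$ that maps some vertex of $Y$ into $Y$ lies in $K$. So $K$ acts cocompactly on $Y$, with stabilizers as in \eqref{eq:stab}.

The complex $Y$ is contractible (compare \cite{KLS}). Indeed, join the points of $A$ to one point of $e$ by arcs with disjoint interiors. Given a simplicial map from a sphere to $Y$, take a crossing of its curves with these arcs that is nearest to an endpoint $x\in A$, and push that curve over $x$. As in Lemma \ref{lem:arc}, this gives a contiguous map into $Y$ with fewer crossings. Only one vertex of $Y$ is disjoint from all the arcs, so the map becomes constant.

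Call a vertex of $Y$ with sides $I,J$ \emph{bad} if $\chi(I)=0$ and both $\chi^I$ and $\chi^J$ are elementary. Let $\sigma$ be a simplex of $Y$. If $\chi$ is non-zero on one of its twists, then $[\chi|_{K_\sigma}]\in\Sigma^2(K_\sigma)$. Otherwise $\chi$ descends to the product in \eqref{eq:stab}, and it is non-zero on the two factors containing $e$ and $e'$. Propositions \ref{prop:prod} and \ref{prop:ext} then give $[\chi|_{K_\sigma}]\in\Sigma^1(K_\sigma)$. Together with Theorem \ref{th:local} for $m=1$, they give $[\chi|_{K_\sigma}]\in\Sigma^2(K_\sigma)$ when $\sigma$ is a vertex that is not bad. By Theorem \ref{th:action}, the full subcomplex $Y^\circ$ on the vertices that are not bad cannot be $1$-connected.

The poset of simplices that meet $Y^\circ$ deformation retracts to $Y^\circ$. We recover $Y$ from it by adding the simplices with only bad vertices in order of decreasing dimension, each time coning off the link in $Y$. So there is such a simplex $\sigma$ whose link is not $1$-connected.

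Let $I\supset e$ and $J\supset e'$ be the sets of marked points in the two discs cut off by $\sigma$. We have $\chi(I)=\chi(J)=0$, so $|I|,|J|\ge3$. The link of $\sigma$ has $Y_I*Y_J$ as a join factor, where $Y_I$ consists of the curves in the first disc that enclose $e$ but not all of $I$, and $Y_J$ is defined similarly. Both are non-empty.

We claim that $Y_I$ is connected if $|I|\ge4$. Put $I$ in convex position with the points of $e$ consecutive, and let $\delta$ be the curve around the segment $e$. Every vertex of $Y_I$ is equal or adjacent to a vertex of the orbit $P_I\cdot\delta$. The twists around straight segments generate $P_I$. Each of them fixes either $\delta$ or the curve around a triangle containing $e$, which is a vertex adjacent to $\delta$. This proves the claim.

The join of a connected complex and a non-empty complex is $1$-connected. Hence $|I|=|J|=3$. As the boundaries of both discs are bad, (S) follows.
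\end{proof}

\begin{lemma}\label{lem:seven}
Property \textup{(S)} fails if $N\ge7$.
\end{lemma}

\begin{proof}
Suppose that (S) holds. Call a set of four points a \emph{tetrad} if the corresponding submatrix of $\chi$ is non-zero and has zero row sums. Take a partition as in (S). The triple $I$ contains at least two edges, so it lies in the support of $\chi^{I\cup R}$. Thus at most one point $r\in R$ has a neighbour in $I\cup R$, and if there is one, then $I\cup\{r\}$ is a tetrad. The same holds for $J$. Every point of $R$ has a neighbour, so $N\le8$.

Let $N=8$. Then in every such partition $R=\{r,r'\}$, the sets $I\cup\{r\}$ and $J\cup\{r'\}$ are tetrads, and all neighbours of $r$ lie in $I$. In particular, any two disjoint edges lie in disjoint tetrads. Take an edge $\{i,r\}$ and the complementary edge $I\setminus\{i\}$ of the tetrad $I\cup\{r\}$. We obtain a tetrad containing $r$ in which $i$ is its only neighbour. This is impossible.

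Let $N=7$. Fix a tetrad $Q$, and note that $D=\Omega\setminus Q$ has $\chi(D)=0$. Let $e,e'$ be complementary edges of $Q$, of weight $\alpha$. By (S), after possibly exchanging $e$ and $e'$, we can write $D=\{x,y,z\}$ so that $e\cup\{x,y\}$ is a tetrad and $\chi(e'\cup\{z\})=0$. Moreover, either $e'\cup\{z,y\}$ is a tetrad, or $y$ has no neighbour in $e'\cup\{z\}$. Accordingly,
\[
(\chi_{xy},\chi_{yz},\chi_{xz})=(\alpha,\alpha,-2\alpha)\quad\text{or}\quad(\alpha,0,-\alpha).
\]
The weights on $D$ decide which alternative occurs, and in the first they determine $\alpha$. Since $Q$ has weights of both signs, the second alternative always occurs, and all weights of $Q$ are $\pm\alpha$.

After scaling, we may write $Q=\{1,2,3,4\}$ with $\chi_{12}=\chi_{34}=1$ and $\chi_{14}=\chi_{23}=-1$. Also $\chi_{xy}=1$, $\chi_{xz}=-1$ and $\chi_{yz}=0$. Using the symmetries of $Q$, the conclusions for $\alpha=1$ and $\alpha=-1$ can be written as
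\begin{align*}
&\{1,2,x,y\}\ \text{is a tetrad},&&\chi(\{3,4,z\})=0,&&\chi_{3y}=\chi_{4y}=0;\\
&\{1,4,x,z\}\ \text{is a tetrad},&&\chi(\{2,3,y\})=0,&&\chi_{2z}=\chi_{3z}=0.
\end{align*}
These give $\chi_{2y}=1$ and $\chi_{4z}=-1$. But the two tetrads give $\chi_{2y}=\chi_{1x}=\chi_{4z}$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:six}
If $N=6$ and \textup{(S)} holds, then $\chi$ is of type \textup{(c)} or \textup{(d)}.
\end{lemma}

\begin{proof}
We use (S) in the following form: if $e,e'$ are disjoint edges and $a,b$ are the other two points, then $\chi(e\cup\{a\})\,\chi(e\cup\{b\})=0$.

Note that $\chi$ is of type (c) as soon as it vanishes on every triple containing exactly one of two given points $x,y$. Indeed, then $\chi_{ij}=-\chi_{ix}-\chi_{jx}=-\chi_{iy}-\chi_{jy}$ for all other $i\neq j$. So $\chi_{ix}=\chi_{iy}=:-r_i$, and the row sums give $\sum r_i=0$ and $\chi_{xy}=0$.

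Given a partition into triples $I$ and $J$, we let $(i,j,k)$ and $(x,y,z)$ denote arbitrary orderings of $I$ and $J$, and put
\[
\tau=\chi(I),\qquad w_i=\chi_{jk},\qquad v_x=\chi_{yz},\qquad t_{ix}=\chi(\{j,k,x\})=\chi(\{i,y,z\}).
\]
Then $\sum w_i=\sum v_x=\tau$, and the row sums of $\chi$ give
\begin{equation}\label{eq:six}
\chi_{ix}+t_{ix}=w_i+v_x-\tau,\qquad\sum_x\chi_{ix}=w_i-\tau,\qquad\sum_xt_{ix}=2w_i-\tau,
\end{equation}
together with the analogous formulas for sums over $i$.

Suppose first that some triple $I$ contains three edges and has $\tau\neq0$. If $v_x\neq0$, then (S) for $\{j,k\}$ and $\{y,z\}$ gives $t_{ix}=0$ for every $i$, so $v_x=\tau/2$. Hence exactly two entries $v_x,v_y$ are non-zero, and $t_{ix}=t_{iy}=0$ for all $i$. These are the values of $\chi$ on the triples separating $x$ from $y$, so $\chi$ is of type (c).

We now assume that $\chi$ vanishes on every triple that contains three edges. Two disjoint edges exist, so (S) provides $I=\{1,2,3\}$ and $J=\{1',2',3'\}$ with $\tau=0$, $w\neq0$ and $v\neq0$. Call a cell $(i,x)\in I\times J$ \emph{null} if $\chi_{ix}=t_{ix}=0$. For such a cell $v_x=-w_i$. We claim:
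\begin{enumerate}[label=$(*)$]
\item if $w_i\neq0$, then either row $i$ has a null cell, or row $i$ of $t$ has just one non-zero entry $t_{ix}$, and $v_x=0$.
\end{enumerate}
Indeed, (S) for $\{j,k\}$ and $\{i,x\}$ gives $\chi_{ix}t_{iy}t_{iz}=0$ for all $x$. By \eqref{eq:six}, row $i$ of $t$ therefore has one or two non-zero entries. If it has two, the third cell is null. If $t_{ix}$ is the only one, then $\{i,y,z\}$ does not contain three edges, so $v_x\chi_{iy}\chi_{iz}=0$. This proves $(*)$. The same statement holds for columns.

We show next that either $\chi$ is of type (c), or $J$ can be labelled so that all three cells $(i,i')$ are null.

\emph{Case 1: one of $w,v$, say $w$, has no zero entry.} Every column with $v_x\neq0$ has a null cell. If $v$ had a zero entry, then two entries of $w$ would be opposite and the third would vanish. So $v$ has no zero entry, and every row and column has a null cell. Thus $w$ and $-v$ have the same set of values. If there are three values, we are done. Otherwise we may take $w=-v=(p,p,-2p)$. Then $(3,3')$ is null. The null cells in the remaining $2\times2$ block meet both of its rows and both of its columns, so they contain one of its diagonals.

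\emph{Case 2: $w=(p,-p,0)$ and $v=(-q,q,0)$, with $pq\neq0$.} If $p\neq\pm q$, then $(*)$ shows that $t$ vanishes on $\{1,2\}\times\{1',2'\}$. By \eqref{eq:six}, $t_{13'}=2p$, $t_{23'}=-2p$ and $t_{33'}=0$. So $\chi$ vanishes on all triples separating $3$ from $3'$, and is of type (c).

Otherwise we may take $p=q$. Then $(*)$ gives $t_{11'}=t_{22'}=0$, so these two cells are null. Suppose that $(3,3')$ is not null, so that $\chi_{33'}=-t_{33'}\neq0$. By \eqref{eq:six},
\[
\chi_{12'}=t_{13'}=t_{32'}=2p-t_{12'} .
\]
Property (S) for $\{1,2'\}$ and $\{3,3'\}$ gives $\chi_{12'}t_{13'}t_{32'}=0$, so $t_{13'}=0$. Symmetrically $t_{23'}=0$. The sum of column $3'$ now gives $t_{33'}=0$, a contradiction.

It remains to consider the situation where all cells $(i,i')$ are null, so that $v=-w$. The symmetric $3\times3$ matrix $(t_{ij'}+t_{ji'})$ has zero diagonal and, by \eqref{eq:six}, zero row sums. Hence it is zero. So $\chi_{ij'}=w_i-w_j-t_{ij'}$ is antisymmetric in $i,j$. Since also $\chi_{i'j'}=-\chi_{ij}$, the character is of type (d).
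\end{proof}

\begin{proof}[Proof of Theorem \ref{th:two}]
Let $[\chi]\notin\Sigma^2(G_\Omega)$. We may assume that $\Omega=\supp\chi$. If $\chi$ is not of type (a) or (b), then Proposition \ref{prop:sep} and Lemmas \ref{lem:seven} and \ref{lem:six} show that it is of type (c) or (d). Conversely, all four types lie outside $\Sigma^2(G_\Omega;\Z)\supset\Sigma^2(G_\Omega)$, by Proposition \ref{prop:out}.
\end{proof}

\subsection{Computation of $\Sigma^m$}

Let $X=\mathcal M_{0,\Omega}$ be the space of configurations $(z_i)_{i\in\Omega}$ on the Riemann sphere modulo M\"obius transformations. It is a smooth variety with fundamental group $G_\Omega$. Its universal cover $\pi:\widetilde X\to X$ is Teichm\"uller space, which is contractible.

For the next two lemmas we assume that $\chi(G_\Omega)=\Z$, and put $H=\ker\chi$. Since the row sums of $\chi$ vanish,
\[
\Phi=\prod_{i<j}(z_i-z_j)^{\chi_{ij}}
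\]
defines a non-constant morphism $X\to\C^*$. In $\overline{\mathcal M}_{0,\Omega}$ it has order $\chi(I)$ along the boundary divisor where the points of $I$ collide. A small loop around this divisor represents a Dehn twist with side $I$, so $\Phi$ induces $\pm\chi$ on fundamental groups. Let $\Psi:\widetilde X\to\C$ be a logarithm of $\Phi\circ\pi$. It is $H$-invariant, and a generator of $G_\Omega/H$ changes it by $\pm2\pi\sqrt{-1}$.

By \cite[Corollaire 5.1]{Verd}, $\Phi$ is a locally trivial fibration outside a finite subset of $\C^*$. Hence $\Psi$ is a locally trivial fibration outside a set $B\subset\C$ that is a finite union of cosets of $2\pi\sqrt{-1}\,\Z$. Choose a closed left half-plane $D_-$ that misses $B$, and let $E$ be the fibre of $\Psi$ over one of its points. Then $E\neq\emptyset$, and $E/H$ is a fibre of $\Phi$. So $E/H$ is a smooth variety and has the homotopy type of a finite complex.

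\begin{lemma}\label{lem:model}
The space $E$ is homotopy equivalent to $\CC^+_\chi$.
\end{lemma}

\begin{proof}
The real oriented blow-up of $\overline{\mathcal M}_{0,\Omega}$ along its boundary is a compact manifold with corners whose interior is $X$. Its universal cover is Harvey's bordification of $\widetilde X$ (\cite{Har}; see also \cite[Chapter XV]{ACG}). The boundary faces of this cover are indexed by the curves. Faces have a common point exactly when their curves form a simplex, and their intersection is then contractible.

Choose compatible collars of the faces of the blow-up, and lift them. We obtain continuous functions $\rho_\gamma:\widetilde X\to(0,1]$, equal to the collar parameter on the collar of the face $\gamma$ and to $1$ elsewhere. For a set $\sigma$ of curves, let $U_\sigma$ be the set where $\rho_\gamma<1$ for all $\gamma\in\sigma$. It is empty unless $\sigma$ is a simplex. For a simplex, $U_\sigma\cong Z_\sigma\times(0,1)^\sigma$ with $Z_\sigma$ contractible. The $\rho_\gamma$ with $\gamma\in\sigma$ are the last coordinates, and the others depend only on the point of $Z_\sigma$.

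A collar parameter is comparable to the modulus of a local equation of the corresponding divisor. By compactness, the locally finite product $\Pi=\prod_\gamma\rho_\gamma^{\chi(T_\gamma)}$ satisfies $C^{-1}\Pi\le|e^\Psi|\le C\,\Pi$ for some constant $C\geq1$.

For $0<\delta<1$, the set $\{\Pi<\delta\}$ is covered by the open sets $U_{\{\gamma\}}$ with $\chi(T_\gamma)>0$. Let $\sigma$ be a simplex of $\CC^+_\chi$. In the coordinates $u_\gamma=-\log\rho_\gamma$,
\[
U_\sigma\cap\{\Pi<\delta\}=\Bigl\{(z,u)\in Z_\sigma\times(0,\infty)^\sigma:\ \sum_{\gamma\in\sigma}\chi(T_\gamma)u_\gamma>g(z)\Bigr\}
\]
for a continuous function $g$. The projection of this set to $Z_\sigma$ has a continuous section and convex fibres, so the set is contractible. By the nerve theorem, $\{\Pi<\delta\}\simeq\CC^+_\chi$, and the inclusions between these sets for different $\delta$ are homotopy equivalences.

For small $\delta$, the sets $\{|e^\Psi|<\delta\}$ are trivial bundles with fibre $E$ over half-planes, so the inclusions between them are homotopy equivalences too. In the chain
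\[
\{\Pi<\delta\}\subset\{|e^\Psi|<C\delta\}\subset\{\Pi<C^2\delta\}\subset\{|e^\Psi|<C^3\delta\},
\]
both composites of two consecutive inclusions are thus homotopy equivalences. Hence so is the middle inclusion.
\end{proof}

The next argument, in which vanishing homology is repeated infinitely often in a cover, goes back to Kapovich \cite{Kap} and to Dimca, Papadima and Suciu \cite{DPS}. It needs no assumption on the singularities of $\Phi$.

\begin{lemma}\label{lem:infinite}
If $H$ is of type $FP_m$, then $E$ is $(m-1)$-acyclic.
\end{lemma}

\begin{proof}
Choose small disjoint closed discs $D_b$ around the points $b\in B$, and disjoint paths joining $D_-$ to a point $b'\in\partial D_b$. The paths should meet $D_-$ and the discs only at their ends. Make all choices invariant under translation by $2\pi\sqrt{-1}$.

The plane deformation retracts onto the union of $D_-$, the paths and the discs. As $\Psi$ is a fibration outside $B$, the inclusion of the preimage of this union in $\widetilde X$ is a homotopy equivalence. Likewise, the preimage of the union of $D_-$ and the paths deformation retracts to $E$. Since $\widetilde X$ is contractible, excision gives isomorphisms of $\Z H$-modules
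\[
\widetilde H_{i}(E)\cong H_{i+1}(\widetilde X,E)\cong\bigoplus_{b\in B}H_{i+1}\bigl(\Psi^{-1}(D_b),\Psi^{-1}(b')\bigr).
\]
A deck transformation identifies the pairs indexed by $b$ and $b+2\pi\sqrt{-1}$. So if one summand is non-zero, then infinitely many are. Thus $\widetilde H_i(E)$ is either zero or not finitely generated over $\Z H$.

Replace $E$ by an equivariantly homotopy equivalent free $H$-complex with finitely many orbits of cells. Let $i<m$, and suppose that $\widetilde H_j(E)=0$ for $j<i$. Then $C_i(E)\to\dots\to C_0(E)\to\Z\to0$ is a partial resolution by finitely generated free modules. Since $H$ is of type $FP_{i+1}$, its module of $i$-cycles is finitely generated, by Schanuel's lemma. So $\widetilde H_i(E)$ is finitely generated, and therefore zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Conditions (1) and (2) are equivalent by \eqref{eq:hur} and Theorem \ref{th:two}.

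Assume (3). The group $G_\Omega$ acts cocompactly on $\CC^+_\chi$, and by \eqref{eq:stab} the character $\chi$ is non-zero on the centre of every simplex stabilizer. Proposition \ref{prop:centre} and Theorem \ref{th:action} give (2).

Assume (2). The characters $\psi$ such that $\psi(I)$ has the same sign as $\chi(I)$ for every $I$ form a relatively open cone in a rational subspace, and they all define the same complex $\CC^+_\chi$. Since $\Sigma^m(G_\Omega;\Z)$ is open, we may therefore assume that $\chi(G_\Omega)=\Z$. By symmetry, $[-\chi]\in\Sigma^m(G_\Omega;\Z)$ as well, so $\ker\chi$ is of type $FP_m$ by Theorem \ref{th:BR}. Lemmas \ref{lem:model} and \ref{lem:infinite} give (3).
\end{proof}

\section{Applications}\label{sec:appl}

We first translate the results into statements about subgroups.

\begin{proof}[Proof of Corollary \ref{cor:sub}]
Theorem \ref{th:main} and Propositions \ref{prop:centre} and \ref{prop:ext} give $\Sigma^m(P_n)=\Sigma^m(P_n;\Z)$. The first assertion then follows from Theorem \ref{th:BR}.

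Let $\phi:P_n\to P_{4m}$ forget strands. The characters of $P_{4m}$ that kill $\phi(H)$ correspond to the characters of $P_n$ that kill $H$ and factor through $\phi$. This correspondence preserves membership in $\Sigma^m$. By Theorem \ref{th:local}, every character outside $\Sigma^m(P_n)$ factors through some $\phi$. This proves the second assertion.

Finally, let $H$ be the kernel of a sum $\chi$ of $m$ integral elementary characters supported on disjoint sets of strands. Then $H$ is not of type $F_m$. No non-zero multiple of $\chi$ factors through fewer than $4m$ strands. So every projection of $H$ to fewer than $4m$ strands has finite index, and is of type $F_\infty$.
\end{proof}

The commutator subgroup of $P_n$ is not finitely generated for $n\ge3$ \cite{KMM}, and the abelianization has rank $\binom n2$. Nevertheless, adjoining to $P_n'$ a number of elements independent of $n$ suffices to reach type $F_m$.

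\begin{cor}
For all $m\geq1$ and $n\geq3$ there is a subgroup $P_n'\le H\le P_n$ of type $F_m$ such that $H/P_n'$ has rank at most $2m(4m-3)$. For $n\ge4$, the least rank of $H/P_n'$ with $H$ finitely presented is exactly five.
\end{cor}

\begin{proof}
The characters that kill $H$ form a rational subspace whose codimension is the rank of $H/P_n'$, and every rational subspace arises in this way. A generic rational subspace of codimension $d$ meets finitely many given subspaces of dimension at most $d$ only in $0$. The characters supported on a given set of $4m$ points form a space of dimension $2m(4m-3)$, so Theorems \ref{th:local} and \ref{th:BR} give the first claim. The largest subspaces in Theorem \ref{th:two} have dimension five, and they meet every subspace of codimension at most four non-trivially. This gives the second.
\end{proof}

It was observed in \cite{KMM} that the complement of $\Sigma^1(P_n)$ is given by the first resonance variety. The same holds in degree two, so Theorem \ref{th:two} also computes the second resonance variety of the braid arrangement.

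\begin{cor}
For $n\ge3$, a non-zero character $\chi$ of $P_n$ lies in $\mathcal R^2(P_n)$ if and only if $[\chi]\notin\Sigma^2(P_n)$.
\end{cor}

\begin{proof}
One implication is \eqref{eq:res}. For the other, we use the maps $P_\Omega\to G_\Omega\to G_S$, for $S\subset\Omega$, and $P_n\to G_{n+1}$. They come from iterated bundles with punctured spheres as fibres, whose cohomology is generated by restrictions of logarithmic classes. By the Leray--Hirsch theorem, the cohomology of each source is a free module over that of its target. So membership in $\mathcal R^1\cup\mathcal R^2$ is preserved in both directions along these maps. By Theorem \ref{th:two} and the proof of Proposition \ref{prop:out}, a character outside $\Sigma^2(P_n)$ lies in $\mathcal R^1(G_{n+1})\cup\mathcal R^2(G_{n+1})$. The K\"unneth formula for $G_{n+1}\times\Z$ then places it in $\mathcal R^2(P_n)$.
\end{proof}

We do not know whether resonance also detects the complement of $\Sigma^m(P_n)$ for $m\ge3$. By Theorem \ref{th:local}, for each $m$ this is a question about the single group $P_{4m}$.

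\begin{thebibliography}{99}

\bibitem{An} G.~W.~Anderson, \emph{A short proof of Selberg's generalized beta formula}, Forum Math. 3 (1991).

\bibitem{ACG} E.~Arbarello, M.~Cornalba and P.~Griffiths, \emph{Geometry of algebraic curves II}, Springer, 2011.

\bibitem{AEM} P.~Ardaiz Gal\'e, M.~Escart\'in Ferrer and C.~Mart\'inez P\'erez, \emph{Actions with a strong fundamental domain and Sigma invariants of groups}, arXiv:2606.26033.

\bibitem{BB} M.~Bestvina and N.~Brady, \emph{Morse theory and finiteness properties of groups}, Invent. Math. 129 (1997).

\bibitem{BNS} R.~Bieri, W.~D.~Neumann and R.~Strebel, \emph{A geometric invariant of discrete groups}, Invent. Math. 90 (1987).

\bibitem{BR} R.~Bieri and B.~Renz, \emph{Valuations on free resolutions and higher geometric invariants of groups}, Comment. Math. Helv. 63 (1988).

\bibitem{BFMWZ} K.-U.~Bux, M.~Fluch, M.~Marschler, S.~Witzel and M.~Zaremsky, \emph{The braided Thompson's groups are of type $F_\infty$}, J. Reine Angew. Math. 718 (2016).

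\bibitem{Del} T.~Delzant, \emph{L'invariant de Bieri--Neumann--Strebel des groupes fondamentaux des vari\'et\'es k\"ahl\'eriennes}, Math. Ann. 348 (2010).

\bibitem{DPS} A.~Dimca, S.~Papadima and A.~Suciu, \emph{Non-finiteness properties of fundamental groups of smooth projective varieties}, J. Reine Angew. Math. 629 (2009).

\bibitem{FM} B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton Univ. Press, 2012.

\bibitem{Ge} R.~Gehrke, \emph{The higher geometric invariants for groups with sufficient commutativity}, Comm. Algebra 26 (1998).

\bibitem{Geo} R.~Geoghegan, \emph{Topological methods in group theory}, Springer, 2008.

\bibitem{GG} D.~L.~Gon\c{c}alves and J.~Guaschi, \emph{The roots of the full twist for surface braid groups}, Math. Proc. Cambridge Philos. Soc. 137 (2004).

\bibitem{Har} W.~J.~Harvey, \emph{Boundary structure of the modular group}, in: Riemann surfaces and related topics, Ann. of Math. Stud. 97, 1981.

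\bibitem{Ha} A.~Hatcher, \emph{On triangulations of surfaces}, Topology Appl. 40 (1991).

\bibitem{Kap} M.~Kapovich, \emph{On normal subgroups in the fundamental groups of complex surfaces}, preprint, 1998.

\bibitem{KLS} A.~Kent, C.~Leininger and S.~Schleimer, \emph{Trees and mapping class groups}, J. Reine Angew. Math. 637 (2009).

\bibitem{KMM} N.~Koban, J.~McCammond and J.~Meier, \emph{The BNS-invariant for the pure braid groups}, Groups Geom. Dyn. 9 (2015).

\bibitem{Liu} Y.~Liu, \emph{A Lefschetz alternative for real characters on smooth quasi-projective varieties}, arXiv:2611.11195.

\bibitem{MMV} J.~Meier, H.~Meinert and L.~VanWyk, \emph{Higher generation subgroup sets and the $\Sigma$-invariants of graph groups}, Comment. Math. Helv. 73 (1998).

\bibitem{MMV2} J.~Meier, H.~Meinert and L.~VanWyk, \emph{On the $\Sigma$-invariants of Artin groups}, Topology Appl. 110 (2001).

\bibitem{PaSu} S.~Papadima and A.~Suciu, \emph{Bieri--Neumann--Strebel--Renz invariants and homology jumping loci}, Proc. London Math. Soc. 100 (2010).

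\bibitem{PS} C.~de Miranda e Pereiro and W.~Sgobbi, \emph{The BNS invariants of the braid groups and pure braid groups of some surfaces}, arXiv:2308.12377.

\bibitem{Renz} B.~Renz, \emph{Geometrische Invarianten und Endlichkeitseigenschaften von Gruppen}, thesis, Frankfurt, 1988.

\bibitem{Rogov} V.~Rogov, \emph{The Bieri--Neumann--Strebel sets of quasi-projective groups}, arXiv:2408.06250.

\bibitem{Suciu} A.~Suciu, \emph{Sigma-invariants and tropical varieties}, Math. Ann. 380 (2021).

\bibitem{Verd} J.-L.~Verdier, \emph{Stratifications de Whitney et th\'eor\`eme de Bertini--Sard}, Invent. Math. 36 (1976).

\bibitem{Ver} P.~Vermeire, \emph{A counterexample to Fulton's conjecture on $\overline M_{0,n}$}, J. Algebra 248 (2002).

\bibitem{Z} M.~Zaremsky, \emph{Separation in the BNSR-invariants of the pure braid groups}, Publ. Mat. 61 (2017).

\end{thebibliography}

\end{document}
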